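\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,a4wide}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bs}{\backslash}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\sqr}{\operatorname{sqr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
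\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Sw}{\operatorname{Sw}}
\newcommand{\Ht}{\operatorname{Ht}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spd}{\operatorname{Spd}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\cre}{\mathrm{cre}}
\newcommand{\ann}{\mathrm{ann}}
\newcommand{\abs}[1]{\left|{#1}\right|}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\sprod}[2]{\left\langle#1,#2\right\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

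\begin{document}

\title[Formal degrees and Fargues--Scholze parameters]{On the formal degrees and the Fargues--Scholze parameters of reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the formal degree conjecture of Hiraga--Ichino--Ikeda up to a factor which takes finitely many values, for every connected reductive group over a $p$-adic field and every $p$, with respect to the parameters of Fargues--Scholze.
The main step computes the Fargues--Scholze parameter of an arbitrary irreducible representation on a ramification subgroup which does not depend on the representation.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$ with residue field of order $q$, and let $G$ be a connected reductive group over $F$.
The same letter will stand for $G(F)$, and $Z$ for the split part of the center.
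Fix a Haar measure on $Z\bs G$.
The \emph{formal degree} of an irreducible square-integrable representation $\pi$ of $G$ is the positive number $d(\pi)$ such that
\[
 \int_{Z\bs G}\abs{(\pi(g)u,u)}^2\,dg=d(\pi)^{-1}
\]
for all unit vectors $u$.

Hiraga, Ichino and Ikeda \cite{HII} conjectured that, for a suitable measure,
\begin{equation}\label{eq: HII}
 d(\pi)=c_\pi\abs{\gamma(0,\Ad\circ\phi,\psi)}
\end{equation}
where $\phi$ is the $L$-parameter of $\pi$ (see also \cite{GR}).
The rational number $c_\pi$ is built from component groups of bounded order, so it takes only finitely many values.
All the growth of $d(\pi)$ should therefore come from the $\gamma$-factor.
For a general $G$, the parameter at our disposal is the semisimple parameter $\phi_\pi:W_F\to{}^LG$ of Fargues--Scholze \cite{FS}.
It is defined by cohomological means, and its definition shows no connection with the formal degree.

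In this paper we prove \eqref{eq: HII} up to a finite ambiguity.
There is no hypothesis on $G$, on $p$ or on the square-integrable representation $\pi$.

In \S\ref{s: K} we attach to every irreducible representation $\pi$ a maximal torus $T$ and an element $\xi_\pi\in\Lie T$, which plays the role of an infinitesimal character.
For square-integrable $\pi$ we obtain an approximate Weyl dimension formula
\[
 d(\pi)\asymp\prod_\alpha\max(1,\abs{\alpha(\xi_\pi)})^{\frac12},
\]
the product being over the absolute roots of $T$ (see Lemma \ref{lem: delta} and Proposition \ref{prop: xi}).

In \S\ref{s: sep} and \S\ref{s: gen} we show that $\xi_\pi$ governs the Fargues--Scholze parameter.
Let $r$ be a representation of ${}^LG$.
Then there is a ramification subgroup $I^t\subset W_F$, \emph{the same for all $\pi$}, on which $r\circ\phi_\pi$ is an explicit sum of characters made from $\xi_\pi$ and the weights of $r$ (Theorem \ref{thm: deep}).
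In particular the Swan conductor satisfies
\[
 q^{\Sw(r\circ\phi_\pi)}\asymp\prod_\nu\max(1,\abs{\sprod{\xi_\pi}{\nu}}),
\]
where $\nu$ runs over the weights of $r$ with multiplicities (Corollary \ref{cor: swan}).

In \S\ref{s: fd} we take $r=\Ad$ and reach the main result (Theorem \ref{thm: main}).
With $a$ denoting the Artin conductor, the ratio
\[
 d(\pi)\big/q^{\frac12a(\Ad\circ\phi_\pi)}
\]
takes only finitely many values as $\pi$ runs over the square-integrable representations of $G$.
So does $d(\pi)/\abs{\gamma(0,\Ad\circ\phi,\psi)}$, where $\phi$ is any discrete parameter which agrees with $\phi_\pi$ on wild inertia.
As a by-product, the number of square-integrable representations with a given Fargues--Scholze parameter is bounded independently of the parameter (Corollary \ref{cor: packets}).
We stress that we do not compute the ratio, and that the finite set depends on $F$ as well as on $G$.
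The exact identity \eqref{eq: HII} is not proved here.

The exact identity is known for inner forms of $\GL_n$ and $\SL_n$ \cite{HII}, for odd special orthogonal groups by Ichino--Lapid--Mao \cite{ILM}, and for unitary, symplectic and even orthogonal groups by Beuzart-Plessis \cite{BP1,BP2}.
Takanashi \cite{Ta} has deduced it for $G_2$ from twisted character identities.
These proofs reach the adjoint $\gamma$-factor through Rankin--Selberg integrals or intertwining operators, and no such route is known for a group such as $E_8$.
For general groups, the known cases concern special families: unipotent representations \cite{FOS}, regular and non-singular supercuspidal representations of tame groups \cite{Schw,Oh}, and constituents of principal series \cite{Ri}.
The work closest to Theorem \ref{thm: deep} is that of Cotner--Feng \cite{CF}, who use modular functoriality to compute Fargues--Scholze parameters on inertia for representations arising from Yu's construction.
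(See also \cite{Fu} for depth zero.)
Our subgroup $I^t$ is smaller than inertia, but we treat all representations and allow arbitrary wild ramification.

The construction of $\xi_\pi$ combines Howe's orbit method \cite{Ho} with a minimal vector argument in the manner of Kempf \cite{Ke}.
In the tame case a similar element appears in the work of Kim--Murnaghan \cite{KM}, and the dictionary between coadjoint orbits and conductors is modeled on the archimedean one of Nelson--Venkatesh \cite{NV}.
For the computation of $\phi_\pi$, the key point is that $T$ splits over a small disc of the Fargues--Fontaine curve, however ramified it is over $F$.
Hyperbolic localization is therefore available over that disc.
We show that the cohomology computing an excursion operator maps to the corresponding cohomology for the centralizer of the large part of $\xi_\pi$.
For this centralizer only finitely many geometric situations occur, up to a twist by a character.
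The map comes from a vanishing statement, Lemma \ref{lem: vanish}.
Its proof is a geometric form of root exchange (cf.~\cite[Lemma 4.4]{ILM}), and resembles the treatment of irrelevant orbits in \cite{FGV}.

Appendix \ref{app: curve} contains the facts about functions on the Fargues--Fontaine curve which are used in \S\ref{s: sep}.

\subsection*{Notation}

Let $\oo$ be the ring of integers of $F$ and $\varpi$ a uniformizer.
We normalize the valuation $v$ on $\bar F$ by $v(\varpi)=1$ and put $\abs{\,\cdot\,}=q^{-v}$.
The character $\psi$ of $F$ is trivial on $\oo$ but not on $\varpi^{-1}\oo$.
The ramification subgroups of $W_F$ in the upper numbering are written $I^t$.
We fix a prime $\ell\ne p$ and an isomorphism $\bar\Q_\ell\simeq\C$.
We write $\Irr G$ for the set of irreducible smooth representations and $\Irr_{\sqr}G$ for the square-integrable ones.
As in \cite{HII}, $\Ad$ is the representation of ${}^LG$ on $\Lie\hat G/\Lie Z(\hat G)^{W_F}$.

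Fix a faithful representation $G\subset\GL(W)$ over $F$ and put $\sprod XY=\tr(XY)$ on $\End W$.
This form is non-degenerate on $\fg=\Lie G$.
Let $\cT$ be a set of representatives for the finitely many conjugacy classes of maximal $F$-tori of $G$.
For $T\in\cT$, $\xi\in\ft=\Lie T$ and $\nu\in X_*(T_{\bar F})$ we put
\[
 \sprod\xi\nu=\sprod\xi{d\nu(1)},\qquad D(\xi)=\prod_\alpha\max(1,\abs{\alpha(\xi)}).
\]
For a root $\alpha$, $\sprod\xi{\alpha^\vee}$ is a fixed non-zero multiple of $\alpha(\xi)$.

The constants implied in $\ll$, $\asymp$, $O(1)$ and the word ``bounded'' may depend on $F$, $G$, $r$ and the auxiliary choices which we fix along the way.
They never depend on $\pi$ or $\xi$.

\section{Compact open subgroups}\label{s: K}

Let $L\subset\fg$ be a sufficiently small multiple of a fixed lattice, and let $L^\perp$ be its dual under $\psi(\sprod\cdot\cdot)$.
Then $K=\exp L$ and $K'=\exp\frac12L$ are pro-$p$ groups, and $\exp$ carries Haar measure to Haar measure.
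For $\pi\in\Irr G$, let $\delta(\pi)$ be the least dimension of an irreducible constituent of $\pi|_K$.
It is a power of $p$.
Hence it divides the dimension of every finite-dimensional $K$-stable subspace of $\pi$.

\begin{lemma}\label{lem: delta}
\begin{enumerate}
\item For $\rho\in\Irr K$ we have $\sum_\pi d(\pi)\le\dim\rho/\vol(Z\bs ZK)$, where the sum is over those $\pi\in\Irr_{\sqr}G$ which contain $\rho$ and on which $Z$ acts by a given character.
\item The ratio $d(\pi)/\delta(\pi)$ takes finitely many values on $\Irr_{\sqr}G$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the sum is non-empty, so that $\rho$ extends to $ZK$ by the given character.
Let $f$ be the diagonal matrix coefficient of a unit vector of $\rho$, extended by zero to $G$.
Then $\norm f^2=\vol(Z\bs ZK)/\dim\rho$.
The same vector gives matrix coefficients $f_\pi$ of the various $\pi$.
They are mutually orthogonal, and $\norm{f_\pi}^2=d(\pi)^{-1}$, $(f,f_\pi)=\norm f^2$.
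The first part is now Bessel's inequality.

The restriction of $\pi$ to the derived group $G_{\mathrm{der}}$ is a finite sum of square-integrable representations, whose formal degrees add up to a fixed multiple of $d(\pi)$.
We apply to each of them the formula of Schneider--Stuhler \cite[\S III.4]{SS}, which gives the formal degree as the value at $1$ of an Euler--Poincar\'e function.
For large $e$ we get
\[
 d(\pi)=\mathrm{const}\cdot\sum_\sigma(-1)^{\dim\sigma}\vol(P_\sigma)^{-1}\dim\pi^{U_\sigma^{(e)}}.
\]
Here $\sigma$ runs over a fixed finite set of facets of the building, $P_\sigma$ is the stabilizer of $\sigma$ in $G_{\mathrm{der}}$, and $U_\sigma^{(e)}$ is an open normal subgroup of $P_\sigma$.
As $L$ is small, $K$ lies in the product of $P_\sigma$ and the center of $G$.
Thus each $\pi^{U_\sigma^{(e)}}$ is $K$-stable.
The volumes are commensurable, so $d(\pi)/\delta(\pi)$ is a positive integral multiple of a fixed number.
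It is bounded by the first part.
\end{proof}

We recall Howe's orbit method \cite{Ho}, in the form \cite[Theorem 17.1]{HC} which includes $p=2$.
There is a bijection between the $K'$-orbits $\mathbf d$ in $\Irr K$ and the $K'$-orbits $O$ in $\fg/L^\perp$ such that
\begin{equation}\label{eq: kirillov}
 \sum_{\rho\in\mathbf d}\dim\rho\cdot\tr\rho(\exp X)=\sum_{\eta\in O}\psi(\sprod\eta X),\qquad X\in L.
\end{equation}
The multiplicity of $\rho$ in $\pi$ depends only on $\mathbf d$.
Hence, as a distribution on $L$, the character of $\pi$ is
\begin{equation}\label{eq: fourier}
 \Theta_\pi\circ\exp=\sum_{\eta\in\fg/L^\perp}\mu_\pi(\eta)\,\psi(\sprod\eta\cdot),\qquad\mu_\pi(\eta)\ge0.
\end{equation}
Let $\Xi_\pi\subset\fg$ be the support of $\mu_\pi$.
We give $\fg$ the norm with unit ball $L$ and put
\[
 \Ht(\eta)=\big[L+[\eta,L]:L\big]=\max_{k\ge0}\big\|{\wedge^k\ad\eta}\big\|.
\]
Note that $\Ht(\eta+Y)=\Ht(\eta)$ if $\norm{\ad Y}\le1$, and that $\Ht\asymp D$ on $\ft$ for $T\in\cT$.

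\begin{lemma}\label{lem: orbit}
We have $\delta(\pi)^2\asymp\min_{\Xi_\pi}\Ht$.
For any $\eta\in\Xi_\pi$ and $g\in G$, the set $\Ad(g)(\eta+L^\perp)$ meets $\Xi_\pi$.
\end{lemma}

\begin{proof}
For $X\in\frac12L$ the operator $(e^{\ad X}-1)/\ad X$ is an automorphism of $L^\perp$.
So $\exp X$ fixes $\eta+L^\perp$ if and only if $[X,\eta]\in L^\perp$, and the orbit of $\eta$ has $\asymp\Ht(\eta)$ elements.
Taking $X=0$ in \eqref{eq: kirillov} gives $(\dim\rho)^2\asymp\Ht(\eta)$, whence the first statement.

Let $L'=L\cap\Ad(g)^{-1}L$.
By \eqref{eq: fourier}, $\Theta_\pi\circ\exp$ is positive on the function $\mathbf 1_{L'}\psi(-\sprod\eta\cdot)$.
It takes the same value on the $g$-conjugate of this function, which is also supported in $L$.
Therefore $\Xi_\pi$ meets $\Ad(g)(\eta+L^\perp)+L^\perp$.
Since $\Xi_\pi$ is stable under $L^\perp$, the second statement follows.
\end{proof}

\begin{lemma}\label{lem: kempf}
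Let $V$ be an algebraic representation of $G$ over $F$, with the norm defined by a lattice.
There are a finite set $\Sigma_V\subset G$ and $\epsilon>0$ with the following property.
If $u\in V$ and $\norm{gu}\ge\norm u$ for all $g\in\Sigma_V$, then $\norm{gu}\ge\epsilon\norm u$ for all $g\in G$.
\end{lemma}

\begin{proof}
By homogeneity and compactness it suffices to work near a given unit vector $u_0$.
Suppose that $0$ lies in the Zariski closure of its orbit.
Then $u_0$ is contracted to $0$ by a cocharacter defined over $F$ \cite[Corollary 4.3]{Ke}, so a single $g$ satisfies $\norm{gu}<\norm u$ for all $u$ near $u_0$.
Otherwise some homogeneous invariant polynomial of positive degree is non-zero at $u_0$.
It keeps the orbits of all $u$ near $u_0$ uniformly away from $0$.
\end{proof}

\begin{proposition}\label{prop: xi}
There is a lattice $L_1\subset\fg$ such that for every $\pi\in\Irr G$ one can find $T\in\cT$ and $\xi_\pi\in\ft$ with
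\[
 \Xi_\pi\cap(\xi_\pi+L_1)\ne\emptyset\qquad\text{and}\qquad\delta(\pi)^2\asymp D(\xi_\pi).
\]
\end{proposition}

\begin{proof}
We apply Lemma \ref{lem: kempf} to $V=\bigoplus_k\End(\wedge^k\fg)$.
Fix $j$ such that $\norm{\ad(\varpi^j\Ad(g)Y)}\le1$ for all $g\in\Sigma_V$ and $Y\in L^\perp$.
Choose $\eta\in\Xi_\pi$ with $\Ht(\varpi^j\eta)$ minimal, so that $\delta(\pi)^2\asymp\Ht(\eta)$.
Lemma \ref{lem: orbit} gives $\Ht(\varpi^j\Ad(g)\eta)\ge\Ht(\varpi^j\eta)$ for $g\in\Sigma_V$.
Hence $\Ht(\eta)\ll\Ht(\eta')$ for all $\eta'$ in the closure of the $G$-orbit of $\eta$.
This closure contains the semisimple part of $\eta$, which is conjugate to some $\eta'\in\ft$ with $T\in\cT$.
Let $k$ be the number of eigenvalues of $\ad\eta$ of absolute value $>1$, and let $\lambda\in F$ be their product.
Then $\abs\lambda=D(\eta')$, and we have shown that
\begin{equation}\label{eq: ht}
 \Ht(\eta)\ll\abs\lambda.
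\end{equation}

Thus the operator $\lambda^{-1}\wedge^k\ad\eta$ is bounded.
It has $1$ as a simple eigenvalue, and its other eigenvalues have absolute value $<1$.
Its characteristic polynomial is therefore $(x-1)P(x)$ with $P\in\oo[x]$ and $P(1)\in\oo^*$.
Evaluating $P/P(1)$ on the operator, we see that the spectral projector $e_\eta$ for the eigenvalue $1$ is bounded.

Let $\fm$ be the reductive subalgebra spanned by $\ft$ and the root spaces with $\abs{\alpha(\eta')}\le1$.
There are finitely many possibilities for $\fm$.
The projector $e_\eta$ is $G$-conjugate to $e_\fm$, the $k$-th exterior power of the projection onto $\fm^\perp$ along $\fm$.
Since $e_\fm$ is fixed by a maximal torus, its geometric orbit is Zariski closed.
So its $G$-orbit is closed and homeomorphic to a quotient of $G$.
Consequently there is $g$ in a fixed compact set which carries $e_\eta$ to $e_\fm$.
Then $\Ad(g)\eta$ normalizes $\fm$, hence lies in $\fm$, and it has determinant $\lambda$ on $\fm^\perp$.

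Write $\Ad(g)\eta=\xi_\pi+Y$ with $\xi_\pi$ in the center of $\fm$ and $Y\in[\fm,\fm]$.
On $\wedge^k\fm^\perp\otimes\fm$, the operator $\wedge^{k+1}\ad(\xi_\pi+Y)$ acts as $\lambda\ad Y$.
By \eqref{eq: ht}, $Y$ is bounded.
Hence $\Ht(\eta)\asymp\Ht(\xi_\pi)\asymp D(\xi_\pi)$.
Finally, $\Xi_\pi$ meets $\xi_\pi+Y+\Ad(g)L^\perp$ by Lemma \ref{lem: orbit}.
\end{proof}

We fix such a pair $(T,\xi_\pi)$ for each $\pi$.

\section{Fargues--Scholze parameters --- the separated case}\label{s: sep}

Let $E/F$ be a finite Galois extension splitting every $T\in\cT$, and let $(r,V)$ be an algebraic representation of $\hat G\rtimes\Gal(E/F)$.
An irreducible representation of $W_F$ is an unramified twist of one with finite image, and $F$ has finitely many extensions of each degree.
By Jordan's theorem on finite linear groups we may therefore enlarge $E$ so that
\begin{equation}\label{eq: jordan}
 \text{$r\circ\phi_\pi|_{W_E}$ is a sum of characters for every $\pi\in\Irr G$.}
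\end{equation}
For $\xi\in\ft$ and $\nu\in X_*(T_E)$ put
\[
 \chi_{\xi,\nu}(a)=\psi\big(\tr_{E/F}(\sprod\xi\nu\log a)\big),\qquad a\in1+p^2\oo_E.
\]
For large $t$ we regard $\chi_{\xi,\nu}$ as a character of $I^t\subset W_E$.
Here the reciprocity map is the one for which the correspondence of \cite{FS} for tori is class field theory \cite[Proposition IX.6.5]{FS}.
Let $m_\nu$ be the multiplicity of $\nu$ as a weight of $r$.

Let $N$ be a large integer.
In this section and in the proof of Theorem \ref{thm: deep}, the constants in $O(1)$ do not depend on $N$.
We call $\xi\in\ft$ \emph{$N$-separated} if every weight $\beta$ of $T$ on $\End W$ satisfies
\[
 \beta(\xi)=0\qquad\text{or}\qquad v(\beta(\xi))\le-6N.
\]
Put $n_\beta=4N$ in the first case and $n_\beta=N+\lfloor-\frac12v(\beta(\xi))\rfloor$ in the second.
Decompose $\End W$ according to the Galois orbits $[\beta]$ of weights, and fix once and for all a lattice $\fA_{[\beta]}$ in each summand.
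Set
\[
 \fA=\bigoplus_{[\beta]}\varpi^{n_\beta}\fA_{[\beta]},\qquad\fl=\fA\cap\fg.
\]
We have $4N\le n_{\beta+\beta'}\le\max(n_\beta,n_{\beta'})$ and $\sprod\xi{[X,Y]}=\sprod{[\xi,X]}Y$.
It follows that
\begin{equation}\label{eq: lattice}
 \fA\cdot\fA\subset\varpi^{4N-O(1)}\fA,\qquad\sprod\xi{[\fA,\fA]}\subset\varpi^{2N-O(1)}\oo.
\end{equation}
Let $R$ be a uniform Banach $F$-algebra with ring of power-bounded elements $R^\circ$.
By \eqref{eq: lattice} and the Campbell--Hausdorff formula, for $g,g'\in1+\varpi^{-O(1)}\fA\otimes R^\circ$ we have
\begin{equation}\label{eq: log}
\begin{gathered}
 \log g\equiv g-1,\qquad\log gg'\equiv\log g+\log g'\pmod{\varpi^{3N}\fA\otimes R^\circ},\\
 \sprod\xi{\log gg'}\equiv\sprod\xi{\log g}+\sprod\xi{\log g'}\pmod{\varpi^NR^\circ}.
\end{gathered}
\end{equation}
In particular $J=\exp\fl$ is a compact open subgroup of $G$, and $\chi_\xi(j)=\psi(\sprod\xi{\log j})$ is a character of $J$.
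This pair is a coarse version of those used by Yu \cite{Yu}.

\begin{proposition}\label{prop: sep}
For every sufficiently large $N$ there exists $t$ with the following property.
If $\xi$ is $N$-separated and $\pi\in\Irr G$ contains the character $\chi_\xi$ of $J$, then
\[
 r\circ\phi_\pi|_{I^t}\simeq\bigoplus_\nu\chi_{\xi,\nu}^{\oplus m_\nu}.
\]
\end{proposition}

The proof occupies the rest of this section.
We use the notation of Appendix \ref{app: curve}.
Thus the Fargues--Fontaine curve $\cX$ over $C$ is the union of a small neighborhood $\Delta=\{\abs z\le1\}$ of the point $x_0$ and of $\Omega=\{\abs z\ge1\}$, and $A=\Delta\cap\Omega$.
The functions on these sets form v-sheaves $\cO_\Delta,\cO_\Omega\subset\cO_A$, and a superscript $\circ$ means norm $\le1$.
The sheaf $\cO_\Delta$ is an $E$-algebra.
The integers $c$ and $c_k$ are those of Lemmas \ref{lem: cousin} and \ref{lem: nondeg}.
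Finally, $\cL_\psi$ is a rank one character sheaf on $\cQ=\cO_A/(\cO_\Delta+\cO_\Omega^\circ)$, and $\varpi^c\cO_A^\circ$ maps to zero in $\cQ$.

\subsection*{Excursion operators}
Choose a model of $V$ over $\bar\Z_\ell$.
We use coefficients in $\Lambda=\bar\Z_\ell/\ell^m$, where $m$ is fixed and $\ell^m>\dim V$.

Let $B$ be a small open neighborhood of $x_0$ in $\Spd F\times\Spd C$.
A point of $B(S)$ gives a divisor $x$ of degree one on $\cX_S$.
We take $B$ so small that $x$ lies in $\{\abs z\le\abs\varpi\}$ and is v-locally the divisor of a function $z_x\in z+\varpi^N\cO_\Delta^\circ$.
This is possible because the map from non-zero sections of $\cO(1)$ to divisors is an $F^*$-torsor, and hence open.

Let $\Gr$ be the Beilinson--Drinfeld Grassmannian of $G$ over $B$ with the two legs $x$ and $x_0$.
Let $o$ be its unit section and $h:\Gr\to\Bun_G$ the natural map.
The loop groups at $x+x_0$ are denoted by $L^+G\subset LG$, and all projections to $B$ by $\pr$.
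Let $\cS$ be the Satake sheaf of $V\boxtimes V^\vee$.\footnote{Depending on how the fiber of the Hecke stack is identified with $\Gr$, one may have to twist $V$ by the Chevalley involution \cite[Proposition VI.12.1]{FS}. This affects $G$ and tori in the same way, so it is absorbed in our normalization of the reciprocity map.}
Fix $n\ge1$ such that $\cS$ is supported on the points $\gamma o$ for which $\gamma^{\pm1}$, as matrices on $W$, have poles bounded by $n(x+x_0)$.
From now on $\Gr$ denotes this closed subspace, which is proper over $B$ and stable under $L^+G$.
We truncate the Grassmannians of subgroups in the same way.

Let $\cS_0$ be the restriction of $\cS$ to the fiber over $x_0$, and $\cS_1$ the constant sheaf on the unit point of that fiber, both extended by zero.
There are maps
\[
 \cS\longrightarrow\cS_0,\qquad\cre:\cS_1\longrightarrow\cS_0,\qquad\ann:\cS_0\longrightarrow\cS_1,
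\]
the last two coming from $1\to V\otimes V^\vee\to1$.
The letter $\cK$ will stand for any of $\cS$, $\cS_0$, $\cS_1$.
These complexes are bounded, overconvergent and $L^+G$-equivariant.

Let $\Pi=\ind_J^G\chi_\xi$ be the compact induction over $\Lambda$, and let $\ev:\Pi\to\chi_\xi$ be evaluation at $1$.
We view $\Pi$ as a sheaf on the open substack $\Bun_G^1$ of trivial bundles and extend it by zero.
Put
\[
 \cH(\cK)=R^0\pr_*(\cK\otimes h^*\Pi).
\]
We need the following facts from \cite[\S\S IX.1--IX.5]{FS}.
\begin{itemize}
\item The sheaf $\cH(\cS)$ is the pullback to $B$ of a smooth representation of $W_F$. Its stalk at $x_0$ is that of $\cH(\cS_0)$, while the stalk of $\cH(\cS_1)$ is $\Pi$.
\item For $w\in W_F$, the endomorphism $\ann\circ w\circ\cre$ of $\Pi$ is induced by an element $S_w$ of the Bernstein center of $G$ over $\bar\Z_\ell$. This element acts on each $\pi\in\Irr G$ by $\tr r(\phi_\pi(w))$.
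\item On the compact induction of $\chi_\xi$ over $\bar\Z_\ell$, the action of $S_w$ depends only on $w$ modulo an open subgroup of wild inertia (which may depend on $\xi$).
\end{itemize}

\subsection*{A vanishing statement}
Let $\tilde\cZ$ be the v-sheaf of pairs $(x,\gamma)$, where $x\in B$ and $\gamma$ is a meromorphic $G$-valued function on $\cX_S$ such that $\gamma^{\pm1}$ have poles bounded by $n(x+x_0)$ and
\[
 \gamma|_\Omega\in\exp(\fl\otimes\cO_\Omega^\circ).
\]
It is proper over $B$ by Lemma \ref{lem: cousin}(4).
The group $J$ acts on it by right multiplication, and $\gamma\mapsto\gamma o$ identifies $\cZ=\tilde\cZ/J$ with a closed subspace of $\Gr$.
Over $\cZ$, the torsor of trivializations of the $G$-bundle is $\tilde\cZ\times^JG$.
Hence $\ev$ defines a map $h^*\Pi|_\cZ\to\cL$, where $\cL$ is the local system attached to $\tilde\cZ$ and $\chi_\xi$.
By \eqref{eq: log} and the definition of $\cL_\psi$, the sheaf $\cL$ is the pullback of $\cL_\psi$ under
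\[
 \cZ\longrightarrow\cQ,\qquad\gamma o\longmapsto\sprod\xi{\log\gamma}.
\]

Let $M$ be the centralizer of $\xi$ in $G$, and write $\fg=\fm\oplus\fm^\perp$.
The lattice $\fl$ is compatible with this decomposition.
Let $y_1,\dots,y_d$ be the coordinates for a basis of $\fl\cap\fm^\perp$.
We extend them to linear forms $\fA\to\oo$ which vanish on $\fl\cap\fm$.
Define a closed subspace
\[
 \cZ'=\{\gamma o\in\cZ:y_i(\log\gamma)\in F+\varpi\cO_\Omega^\circ\text{ for all }i\}.
\]

\begin{lemma}\label{lem: vanish}
We have $R\pr_*\big((\cK\otimes\cL)|_{\cZ\setminus\cZ'}\big)=0$.
\end{lemma}

\begin{proof}
Put $e=c_{2n}+c+1$; this does not depend on $N$.
Let $Q$ be the image of
\[
 \kappa:\cZ\longrightarrow B\times\big(\cO_\Omega/(F+\varpi^{e+c}\cO_\Omega^\circ)\big)^d,\qquad\gamma o\longmapsto\big(x,(y_i(\log\gamma))_i\big).
\]
The map is well defined by \eqref{eq: log}.
Since $\cZ\times_Q\cZ$ is closed in $\cZ\times_B\cZ$, the map $\kappa:\cZ\to Q$ of small v-sheaves is quasi-compact and quasi-separated.
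So $R\kappa_*$ commutes with base change \cite[Proposition 17.6]{Sc2}.
Also $\cZ\setminus\cZ'$ is the preimage of an open subspace of $Q$.
It is therefore enough to show that $R\Gamma(\cZ_s,\cK\otimes\cL)=0$ for the fiber $\cZ_s$ over each geometric point $s$ of this open subspace.
By overconvergence we may take $s=\Spa(C',\oo_{C'})$.
After enlarging $C'$, it lifts to a point $\gamma_s$ of $\tilde\cZ$.

Choose $i$ with $y_i(\log\gamma_s)\notin F+\varpi\cO_\Omega^\circ$, and put $f=\varpi^{-e}y_i(\log\gamma_s)$.
By Lemma \ref{lem: cousin}(3), $f\notin\cO_\Delta+\varpi^{-c_{2n}}\cO_A^\circ$.
By \eqref{eq: log}, $f$ is congruent modulo $\varpi^c\cO_A^\circ$ to
\[
 \varpi^{-e}y_i(\gamma_s-1)(z_x/z)^n\in z^{-2n}\cO_\Delta.
\]
Lemma \ref{lem: nondeg} now provides $b\in\oo[z]$ such that the pullback $\cL_f$ of $\cL_\psi$ under $\tau\mapsto[\tau]bf$ is a non-trivial local system on the perfectoid unit disc $\mathbb B$ over $C'$.

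Define $H\in\fm^\perp$ by
\[
 \sprod\xi{[H,Y]}=\varpi^{-e}y_i(Y),\qquad Y\in\fg.
\]
The component of $H$ in the root space of $\alpha$ has valuation at least
\[
 -v(\alpha(\xi))-n_\alpha-O(1)=n_\alpha-2N-O(1).
\]
Thus $H\in\varpi^{-2N-O(1)}\fA$, and $[H,\fl]\subset\varpi^{2N-O(1)}\fl$ by \eqref{eq: lattice}.
For $\tau\in\mathbb B$ let $u=\exp([\tau]bH)\in G(\cO_\Delta)$.
It acts on $\Gr$ through $L^+G$.

Let $\gamma o\in\cZ_s$.
On $A$ we have $\gamma^{-1}u\gamma u^{-1}\in\exp(\varpi^{2N-O(1)}\fl\otimes\cO_A^\circ)$.
By Lemma \ref{lem: cousin}(1), \eqref{eq: lattice} and successive approximation, over the limit of a tower of v-covers, we can write
\[
 \gamma^{-1}u\gamma u^{-1}=g_1g_2,\qquad g_1\in\exp(\varpi^N\fl\otimes\cO_\Omega^\circ),\quad g_2\in\exp(\varpi^N\fl\otimes\cO_\Delta^\circ).
\]
The functions $\gamma g_1$ on $\Omega$ and $u\gamma u^{-1}g_2^{-1}$ on $\Delta$ glue to a point $\gamma'$ of $\tilde\cZ$.
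We have $\gamma'o=u\gamma o$ and $\kappa(\gamma'o)=\kappa(\gamma o)$.
The same applies to $u^{-1}$, so $u$ is an automorphism of $\cZ_s\times\mathbb B$ over $\mathbb B$.
Moreover $\sprod\xi{\log g_2}\in\cO_\Delta$, so in $\cQ$ we have
\[
 \sprod\xi{\log\gamma'}=\sprod\xi{\Ad(u)\log\gamma}=\sprod\xi{\log\gamma}+[\tau]b\,\varpi^{-e}y_i(\log\gamma)=\sprod\xi{\log\gamma}+[\tau]bf.
\]
For the second equality, the terms of order at least two in $H$ lie in $\varpi^{2N-O(1)}\cO_A^\circ$.
For the third, $\varpi^{-e}y_i(\log\gamma)\in f+F+\varpi^c\cO_\Omega^\circ$ on $\cZ_s$.

Hence $u^*(\cK\otimes\cL)\simeq\cK\otimes\cL\otimes\cL_f$.
Pushing forward to $\mathbb B$, we find that the constant complex $R\Gamma(\cZ_s,\cK\otimes\cL)$ is isomorphic to its twist by $\cL_f$.
Its cohomology groups are then killed by $\zeta-1$ for some root of unity $\zeta\ne1$ of $p$-power order.
As $\zeta-1$ is a unit in $\Lambda$, they vanish.
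\end{proof}

\subsection*{Passage to the centralizer}
Choose a cocharacter of $T_E$ which is orthogonal to exactly those weights $\beta$ of $\End W$ with $\beta(\xi)=0$.
It splits $W_E$ into blocks and defines opposite parabolic subgroups $P=MU$ and $MU^-$ of $G_E$.
The legs lie in $\Delta$ and $\cO_\Delta$ is an $E$-algebra, so over $B$ we have the usual diagram
\[
 \Gr\xleftarrow{\ \iota\ }\Gr_P\xrightarrow{\ \varrho\ }\Gr_M.
\]
Let $\bar M$ be the torus $M/M_{\mathrm{der}}$.
Consider the open and closed part of $\Gr_M$ where the total degree in $X_*(\bar M_E)$ is zero.
Inside it, let $\cU$ be the locus of points $m_0o$, where $m_0$ is a meromorphic $M$-valued function on $\cX_S$ with poles only at the legs, such that the coordinates of $m_0-1$ in a basis of $\varpi^N\fA$ have norm $<1$ on $\Omega$.
This is an open neighborhood of $o$, because $\Bun_M^1$ is open.
As $m_0$ commutes with $\xi$, only the weights with $n_\beta=4N$ enter.
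Hence
\begin{equation}\label{eq: finite}
 \text{for given $N$ there are only finitely many possibilities for $(M,\cU)$.}
\end{equation}
Let $\cL_M$ be the pullback of $\cL_\psi$ to $\cU$ under $m_0o\mapsto\sprod\xi{\log m_0}$.
Put $\Sigma=\varrho^{-1}(\cU)$.
For a subspace $Y$ of $\Gr$ we abbreviate $\Sigma\cap\iota^{-1}(Y)$ to $\Sigma\cap Y$.

\begin{lemma}\label{lem: parabolic}
\begin{enumerate}
\item The map $\Sigma\cap\cZ\to\cU$ is proper.
\item On $\Sigma\cap\cZ$ we have $\iota^*\cL=\varrho^*\cL_M$.
\item The image of $\Sigma\cap\cZ'$ in $\Gr$ lies in the interior of $\cZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\gamma o,m_0o)$ be a point of $\cZ\times_B\cU$ and put $k=m_0^{-1}\gamma$.
The point comes from $\Sigma$ if and only if $k\in LU\cdot L^+G$.
The big cell $UMU^-$ is defined by the non-vanishing of the block corner minors $\sigma_j$ on $\GL(W_E)$, which are left $U$-invariant.
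If $k\in LU\cdot L^+G$, then the $\sigma_j(k)$ have no poles.

Suppose conversely that the $\sigma_j(k)$ have no poles.
We have $\norm{\sigma_j(k)-1}<1$ on $A$, hence on $\Delta$ by Lemma \ref{lem: cousin}(2).
So the $\sigma_j(k)$ are units on $\Delta$, and
\[
 k=u_1k_Mu_2,\qquad u_1\in U,\quad k_M\in M,\quad u_2\in U^-,
\]
where the factors are meromorphic on $\Delta$ with poles only at the legs.
By uniqueness of this factorization, $k\in LU\cdot L^+G$ if and only if $k_M$ and $u_2$ have no poles.
The absence of poles is a closed condition.
So $\Sigma\cap\cZ$ is closed in $\cZ\times_B\cU$, which proves the first part.

Now assume that the point comes from $\Sigma$.
On $A$, Gaussian elimination and \eqref{eq: lattice} show that $u_1$, $k_M$, $u_2$ lie in $1+\varpi^{-O(1)}\fA\otimes\cO_A^\circ$.
By Lemma \ref{lem: cousin}(2), $\log k_M\in\fm\otimes\cO_\Delta$.
Since $\xi$ is orthogonal to $\log u_1$ and $\log u_2$, \eqref{eq: log} gives $\sprod\xi{\log\gamma}=\sprod\xi{\log m_0}$ in $\cQ$.
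This is the second part.

By \eqref{eq: log} again, the $\fm$-component of $\log\gamma$ is congruent to $\log k_M$ modulo $\varpi^N\fl\otimes\cO_A^\circ$.
By Lemma \ref{lem: cousin}(3), its coordinates in a basis of $\fl\cap\fm$ lie in $F+\varpi\cO_\Omega^\circ$.
If $\gamma o\in\cZ'$, the same holds for the remaining coordinates.
After multiplying $\gamma$ by an element of $J$ we then have $\gamma-1\in\varpi\fA\otimes\cO_\Omega^\circ$.
The condition that the coordinates of $\gamma-1$ in a basis of $\fA$ have norm $<1$ is open on the torsor of trivializations over $h^{-1}(\Bun_G^1)$.
Thus $\gamma o$ is an interior point of $\cZ$.
\end{proof}

We obtain maps of complexes on $B$, natural in $\cK$:
\begin{equation}\label{eq: alpha}
\begin{aligned}
 R\pr_*(\cK\otimes h^*\Pi)\longrightarrow R\pr_*(\cK|_\cZ\otimes\cL)
 &\xleftarrow{\ \sim\ }R\pr_*R\Gamma_{\cZ'}(\cK|_\cZ\otimes\cL)\\
 &\longrightarrow R\pr_*\big((R\varrho_!\iota^*\cK)|_\cU\otimes\cL_M\big).
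\end{aligned}
\end{equation}
The first is restriction followed by $\ev$.
The second forgets the supports, and is invertible by Lemma \ref{lem: vanish}.
For the third, we pull back to the open subspace of $\Sigma$ lying over the interior of $\cZ$.
By Lemma \ref{lem: parabolic}, the support $\Sigma\cap\cZ'$ is contained in this subspace and is proper over $\cU$, and $\cL$ becomes $\varrho^*\cL_M$.
So cohomology with this support maps to $R\varrho_!$.
For $\cK=\cS_1$ the composite \eqref{eq: alpha} is $\ev:\Pi\to\Lambda$.

\begin{proof}[Proof of Proposition \ref{prop: sep}]
Write $V=\bigoplus_{\nu}V_{\nu}$ under the connected center of $\hat M$, with $\nu\in X_*(\bar M_E)$.
Since $\xi$ is orthogonal to the coroots of $M$, the character $\chi_{\xi,\nu}$ makes sense for such $\nu$.
The constant term functor corresponds to restriction from $\hat G$ to $\hat M$, compatibly with fusion \cite[Propositions VI.7.13, VI.9.6 and \S VI.11]{FS}.
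In total degree zero it involves no shift.
Therefore
\[
 (R\varrho_!\iota^*\cS)|_\cU=\bigoplus_\nu\cS_\nu,
\]
where $\cS_\nu$ is the Satake sheaf of $V_\nu\boxtimes V_\nu^\vee$ for $M$, restricted to $\cU$.
Over $x_0$, the maps $\cre$ and $\ann$ become the sums of the corresponding maps $\cre_\nu$ and $\ann_\nu$, and $\ann_\nu\circ\cre_\nu=\dim V_\nu$.

The possible choices of $m_0$ form a torsor on $\cU$ under a compact open subgroup of $M\cap J$, and $\cL_M$ is attached to this torsor by $\chi_\xi$.
On this subgroup, $\chi_\xi$ is the pullback of a character $\theta$ of $\bar M$ with values in $\mu_{p^\infty}$.
So $\cL_M$ is the pullback of the sheaf $\theta$ on $\Bun^1_{\bar M}$.
On the support of $\cS_\nu$, the map to $\Gr_{\bar M}$ factors through the section $x\mapsto\nu\cdot x-\nu\cdot x_0$.
Hence $\cS_\nu\otimes\cL_M=\cS_\nu\otimes\pr^*\cL_\nu$, where $\cL_\nu$ is the pullback of $\theta$ along that section.
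The local system $\cL_\nu$ on $B$ is trivialized at $x_0$.
By the case of tori \cite[Proposition IX.6.5]{FS}, it comes from the character $a\mapsto\theta(N_{E/F}\nu(a))$ of $E^*$.
This character equals $\chi_{\xi,\nu}$ on an open subgroup which depends only on $N$.

Let $\mathbb D\cS_\nu$ be the Verdier dual relative to $B$.
It commutes with base change, since $\cS_\nu$ is universally locally acyclic.
The dual of $\ann_\nu$ is a class in $H^0_c(\cU_{x_0},\mathbb D\cS_\nu)$, which is the stalk of $R^0\pr_!\mathbb D\cS_\nu$ at $x_0$.
This class extends to a section over an open neighborhood $B'$ of $x_0$.
\emph{By \eqref{eq: finite} we may choose $B'$ to depend only on $N$.}
Pairing with the section gives a map $R^0\pr_*\cS_\nu\to\Lambda$ on $B'$, whose stalk at $x_0$ is restriction to the fiber followed by $\ann_\nu$.
We twist it by $\cL_\nu$ and compose with \eqref{eq: alpha}.
The result is a map of sheaves
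\[
 \alpha_\nu:\cH(\cS)|_{B'}\longrightarrow\cL_\nu|_{B'}.
\]
By the naturality of \eqref{eq: alpha} in $\cK$, on the stalks at $x_0$ we have
\begin{equation}\label{eq: relations}
 \sum_\nu\alpha_\nu=\ev\circ\ann,\qquad\alpha_\nu\circ\cre=\dim V_\nu\cdot\ev.
\end{equation}

Let $E_\infty$ be a completed Lubin--Tate extension of $E$.
The component of $\Spd E_\infty\times\Spd C$ through a lift of $x_0$ is a punctured perfectoid open disc.
We shrink $B'$ so that it is the image of a small closed disc around this lift.
Then $B'$ is connected, and so it has a monodromy group inside the inertia group of $E$.
The image of this group in $\oo_E^*$ contains the stabilizer of the closed disc, which is open.
Let $\Gamma$ be the intersection of the monodromy group with wild inertia.
It is a pro-$p$ group with open image in $\oo_E^*$.
We replace it by an open subgroup on which each $\cL_\nu$ is given by $\chi_{\xi,\nu}$.
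The group $\Gamma$ depends only on $N$.

The maps $\alpha_\nu$ are $\Gamma$-equivariant on stalks.
For $w\in\Gamma$, \eqref{eq: relations} gives
\[
 \ev\circ S_w=\sum_\nu\alpha_\nu\circ w\circ\cre=s(w)\,\ev,\qquad\text{where }s(w)=\sum_\nu\dim V_\nu\cdot\chi_{\xi,\nu}(w).
\]
Since $S_w$ commutes with $G$, it acts on $\Pi$ by the scalar $s(w)$.

It remains to return to characteristic zero.
Let $\tilde\Pi=\ind_J^G\chi_\xi$ over $\bar\Z_\ell$, which is a free module.
Both $s(w)$ and the action of $S_w$ on $\tilde\Pi$ factor through a finite quotient $\bar\Gamma$ of $\Gamma$.
For an irreducible character $\eta$ of the $p$-group $\bar\Gamma$ put
\[
 S_\eta=|\bar\Gamma|^{-1}\sum_{w\in\bar\Gamma}\eta(w^{-1})S_w.
\]
On any $\pi\in\Irr G$ containing $\chi_\xi$, it acts by the multiplicity of $\eta$ in $r\circ\phi_\pi|_\Gamma$.
Irreducible representations separate the elements of the Hecke algebra, so
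\[
 \prod_{i=0}^{\dim V}(S_\eta-i)=0\quad\text{on }\tilde\Pi.
\]
We have shown that $S_\eta\equiv i_0\pmod{\ell^m}$ on $\tilde\Pi$, where $i_0$ is the multiplicity of $\eta$ in $s$.
For $i\ne i_0$ we have $\ell^m\nmid i_0-i$.
So $S_\eta-i$ is $i_0-i$ times an operator congruent to $1$ modulo $\ell$, and it is injective.
Hence $S_\eta=i_0$ on $\tilde\Pi$, and $r\circ\phi_\pi|_\Gamma$ has character $s$.

By \eqref{eq: jordan}, this is an identity between sums of characters of the image of $\Gamma$ in $\oo_E^*$.
That image is open, so it contains the image of $I^t$ for some $t$ depending only on $N$.
\end{proof}

\section{Fargues--Scholze parameters --- the general case}\label{s: gen}

We keep $r$ and $E$ as in \S\ref{s: sep}.

\begin{theorem}\label{thm: deep}
There exists $t$ such that for every $\pi\in\Irr G$
\[
 r\circ\phi_\pi|_{I^t}\simeq\bigoplus_\nu\chi_{\xi_\pi,\nu}^{\oplus m_\nu}.
\]
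\end{theorem}

\begin{proof}
Fix a large $N_0$.
The intervals $[-7N,-N)$ with $N=7^jN_0$, $0\le j\le\dim\End W$, are disjoint.
So one of them contains none of the numbers $v(\beta(\xi_\pi))$, where $\beta$ runs over the weights of $T$ on $\End W$.
Fix the corresponding $N$.

The weights with $v(\beta(\xi_\pi))\ge-N$ form a Galois-stable set.
Let $\xi$ be the projection of $\xi_\pi$ to their common kernel in $\ft$, along a complement chosen once and for all for each such set.
Then $\xi_\pi-\xi\in\varpi^{-N-O(1)}L$.
Every other weight satisfies $v(\beta(\xi))=v(\beta(\xi_\pi))<-7N$.
Thus $\xi$ is $N$-separated.

The lattice $\fl$ attached to $\xi$ lies in $\varpi^{4N-O(1)}L$.
Hence $\fl\subset L$ and $\xi_\pi+L_1\subset\xi+\fl^\perp$.
By \eqref{eq: fourier}, the multiplicity of $\chi_\xi$ in $\pi|_J$ is the sum of $\mu_\pi(\eta)$ over $\eta\in(\xi+\fl^\perp)/L^\perp$.
It is positive by Proposition \ref{prop: xi}, so Proposition \ref{prop: sep} applies.
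Finally $\chi_{\xi,\nu}=\chi_{\xi_\pi,\nu}$ on $I^t$ once $t$ is large in terms of $N$, and only finitely many $N$ occur.
\end{proof}

\begin{corollary}\label{cor: swan}
For $\pi\in\Irr G$ we have
\[
 q^{\Sw(r\circ\phi_\pi)}\asymp\prod_\nu\max(1,\abs{\sprod{\xi_\pi}\nu})^{m_\nu}.
\]
In particular, $q^{\Sw(\Ad\circ\phi_\pi)}\asymp D(\xi_\pi)\asymp\delta(\pi)^2$.
\end{corollary}

\begin{proof}
The Swan conductor is $\int_0^\infty\operatorname{codim}V^{I^s}\,ds$.
The range $s\le t$ contributes at most $t\dim V$.
For $s\ge t$, the logarithm maps the image of $I^s$ in $E^*$ onto an ideal of $\oo_E$ of valuation $s+O(1)$.
So the set of $s\ge t$ for which $\chi_{\xi_\pi,\nu}$ is non-trivial on $I^s$ has length $\max(0,-v(\sprod{\xi_\pi}\nu))+O(1)$.
This proves the first formula.
The non-zero weights of $\Ad$ are the coroots, so the second follows from Proposition \ref{prop: xi}.
\end{proof}

\section{Formal degrees}\label{s: fd}

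Recall that an $L$-parameter $\phi:W_F\times\SL(2,\C)\to{}^LG$ is discrete if $\Ad\circ\phi$ has no non-zero invariant vector.
In this case $\gamma(0,\Ad\circ\phi,\psi)$ is finite and non-zero \cite{HII}.

\begin{theorem}\label{thm: main}
Let $G$ be a connected reductive group over a finite extension $F$ of $\Q_p$.
There is a finite set $\mathcal C$ of positive real numbers such that for every $\pi\in\Irr_{\sqr}G$:
\begin{enumerate}
\item $d(\pi)\,q^{-\frac12a(\Ad\circ\phi_\pi)}\in\mathcal C$;
\item $d(\pi)\abs{\gamma(0,\Ad\circ\phi,\psi)}^{-1}\in\mathcal C$ for every discrete $L$-parameter $\phi$ whose restriction to wild inertia is conjugate to that of $\phi_\pi$.
\end{enumerate}
\end{theorem}

The second part applies to any local Langlands correspondence which refines that of Fargues--Scholze.

\begin{proof}
By Corollary \ref{cor: swan}, $\delta(\pi)q^{-\frac12\Sw(\Ad\circ\phi_\pi)}$ is bounded above and below.
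It is an integral power of $\sqrt p$, so it takes finitely many values.
By Lemma \ref{lem: delta}(2) the same holds for $d(\pi)q^{-\frac12\Sw(\Ad\circ\phi_\pi)}$.
The Artin and Swan conductors differ by an integer between $0$ and $\dim G$, which gives the first part.

For the second part, $\Sw(\Ad\circ\phi)=\Sw(\Ad\circ\phi_\pi)$ and
\[
 \abs{\gamma(0,\Ad\circ\phi,\psi)}=q^{\frac12a(\Ad\circ\phi)}\abs{\frac{L(1,\Ad\circ\phi)}{L(0,\Ad\circ\phi)}}.
\]
So it suffices to show that only finitely many functions $L(s,\Ad\circ\phi)$ occur for discrete $\phi$.
For this it is enough to bound the order of the Frobenius $f$ on the inertia invariants of $\Ad\circ\phi$.
This is clear on the center of $\Lie\hat G$.
Let $\fh$ be the algebra of inertia invariants in the derived algebra of $\Lie\hat G$; it is reductive.
A power of the image of Frobenius centralizes the image of $\phi$, so $f$ has finite order on $\fh$ by discreteness.

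On the center of $\fh$, $f$ preserves the cocharacter lattice of a torus of bounded rank, so its order is bounded.
There are finitely many possibilities for the pair consisting of $[\fh,\fh]$ and the map from $\mathfrak{sl}_2$ given by $\phi$.
The element $f$ lies in the automorphism group of this pair, and its centralizer there is finite by discreteness.
Its conjugacy class is therefore open.
An algebraic group has only finitely many open conjugacy classes, so the order of $f$ on $[\fh,\fh]$ is bounded as well.
\end{proof}

\begin{corollary}\label{cor: packets}
The number of $\pi\in\Irr_{\sqr}G$ for which the character of $Z$ and the restriction of $\phi_\pi$ to wild inertia are prescribed is bounded.
In particular, the fibers of $\pi\mapsto\phi_\pi$ on $\Irr_{\sqr}G$ have bounded cardinality.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm: deep} to a faithful $r$.
For each weight $\nu$ of $r$, the number $\sprod{\xi_\pi}\nu$ lies in one of at most $\dim V$ prescribed cosets of a fixed lattice in $E$.
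The weights span $X_*(T_E)$.
So the sets $\xi_\pi+L_1$ are covered by a bounded number of cosets of $L^\perp$.
By \eqref{eq: kirillov} and Proposition \ref{prop: xi}, each $\pi$ under consideration contains a member $\rho$ of a subset of $\Irr K$ of bounded size, with $\dim\rho\asymp D(\xi_\pi)^{\frac12}\asymp d(\pi)$.
By Lemma \ref{lem: delta}(1), each $\rho$ arises in this way from a bounded number of $\pi$.
For the last statement, $\phi_\pi$ determines the character by which $Z$ acts on $\pi$ \cite[Theorem I.9.6]{FS}.
\end{proof}

\appendix

\section{Functions on the Fargues--Fontaine curve}\label{app: curve}

Let $C$ be the tilt of the completion of $\bar F$.
We work on the v-site of perfectoid spaces $S$ over $C$.
Let $\cX_S$ be the Fargues--Fontaine curve of $S$ over $F$.
Put $\cX=\cX_C$, and let $x_0\in\cX$ be the point given by the untilt.
Choose sections $t_0,t_1$ of $\cO(1)$ with $t_0\ne0$, $t_0(x_0)=0$ and $t_1(x_0)\ne0$.
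Put $z=t_0/t_1$ and
\[
 \Delta=\{\abs z\le1\},\qquad\Omega=\{\abs z\ge1\},\qquad A=\Delta\cap\Omega.
\]
These are quasi-compact open subsets of $\cX$.
Multiplying $t_1$ by a power of $\varpi$ shrinks $\Delta$ towards $x_0$.
So we may assume that $\Delta$ lifts both to $\cX\times_FE$ and to the standard $\Z$-cover of $\cX$.

For $Y=\Delta,\Omega,A$, let $Y_S$ be the preimage of $Y$ in $\cX_S$, and let $\cO_Y$ be the v-sheaf $S\mapsto\cO(Y_S)$.
The two liftings make $\cO_\Delta$ an $E$-algebra, compatibly with $E\subset\bar F$ at $x_0$, and provide Teichm\"uller lifts $[\tau]\in\cO_\Delta$ of functions $\tau$ on $S$.
For affinoid $S$, $\cO_Y(S)$ is a Banach $F$-algebra under the supremum norm, normalized by $\norm\varpi=q^{-1}$.
Its unit ball is $\cO_Y^\circ(S)$.
We also write $F$ for the v-sheaf of continuous maps to $F$.

For $f\in\cO_Y(S)$, the condition $\norm f\le1$ is closed on $S$ and the condition $\norm f<1$ is open.
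To see this, let $S=\Spa(R,R^+)$.
A pro-\'etale perfectoid cover of $Y$ gives a cover of $Y_S$ by finitely many affinoids whose rings have tilts $R'\hat\otimes_CR$.
By the approximation lemma \cite[Corollary 6.7]{Sc1} we may replace $f$ by a finite sum $\sum a_i\otimes r_i$ in the tilt.
The $a_i$ can be taken as nearly orthogonal as we wish.
So the norm on the fiber at $s$ is a uniform limit of continuous functions $\max_i\norm{a_i}\abs{r_i(s)}$.

\begin{lemma}\label{lem: cousin}
\begin{enumerate}
\item The sequence $0\to F\to\cO_\Omega\oplus\cO_\Delta\to\cO_A\to0$ is exact, and there is an integer $c\ge0$ with $\varpi^c\cO_A^\circ\subset\cO_\Omega^\circ+\cO_\Delta^\circ$.
\item The restriction maps from $\cO_\Delta$ and $\cO_\Omega$ to $\cO_A$ are isometries.
\item We have $\cO_\Omega\cap(\cO_\Delta+\varpi^{c+1}\cO_A^\circ)\subset F+\varpi\cO_\Omega^\circ$.
\item Let $\mathcal D$ be an effective relative divisor on $\cX_S$ which is disjoint from $\Omega_S$. The sections of $\cO(\mathcal D)$ of norm $\le1$ on $\Omega$ form a v-sheaf which is proper over $S$.
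\end{enumerate}
\end{lemma}

\begin{proof}
We have $H^0(\cX_S,\cO)=F(S)$, and $H^1(\cX_S,\cO)=0$ if $S$ is strictly totally disconnected \cite[Proposition II.2.5]{FS}.
This gives exactness.
Suppose that no $c$ works.
Then for each $k$ there are an affinoid $S_k$ and $f_k\in\varpi^k\cO_A^\circ(S_k)$ which is not v-locally in $\cO_\Omega^\circ+\cO_\Delta^\circ$.
Let $S$ be a strictly totally disconnected cover of the product of the $S_k$ over $C$.
It is a v-cover of every $S_k$, and the open mapping theorem over $S$ gives a contradiction.

Let $f\in\cO_\Delta$ have norm $\le1$ on $A$.
Write $\varpi^cf=f_1+f_2$ on $A$ with $f_1\in\cO_\Omega^\circ$ and $f_2\in\cO_\Delta^\circ$.
Then $f_1$ and $\varpi^cf-f_2$ glue to an element of $F$, which lies in $\oo$.
So $f$ has norm $\le q^c$ on $\Delta$.
Applying this to scalar multiples of the powers of $f$ gives (2) for $\Delta$.
The case of $\Omega$ is symmetric, and (3) follows from (1) by the same gluing.

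For (4), evaluate sections at $\deg\mathcal D+1$ classical points of $\Omega$.
A line bundle of degree $-1$ has no sections, and its $H^1$ is a separated v-sheaf \cite[Proposition II.2.5]{FS}.
Hence evaluation is a closed immersion into a product of affine lines.
It identifies the sheaf in question with a closed subspace of a compactified unit polydisc.
\end{proof}

Put $\cQ=\cO_A/(\cO_\Delta+\cO_\Omega^\circ)$.
By Lemma \ref{lem: cousin}(1), $\cO_\Omega/\cO_\Omega^\circ\to\cQ$ is an extension of sheaves of groups with kernel $F/\oo$.
Pushing it out by $\psi$ gives a rank one local system $\cL_\psi$ on $\cQ$, multiplicative for the addition of $\cQ$.
Sheaves of this kind are the kernels of the Fourier transform of Ansch\"utz--Le Bras \cite{AL}.

\begin{lemma}\label{lem: nondeg}
For every $k\ge1$ there is an integer $c_k\ge0$ with the following property.
Let $C'/C$ be complete and algebraically closed, and let $\mathbb B$ be the perfectoid closed unit disc over $C'$, with coordinate $\tau$.
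Let $f\in z^{-k}\cO_\Delta(C')$.
Assume that the pullback of $\cL_\psi$ under
\[
 \mathbb B\longrightarrow\cQ,\qquad\tau\longmapsto[\tau]bf
\]
is trivial for all $b\in\oo[z]$.
Then $f\in\cO_\Delta(C')+\varpi^{-c_k}\cO_A^\circ(C')$.
\end{lemma}

\begin{proof}
The $f\in\cO_A(C')$ for which all these pullbacks are trivial form an $\oo[z]$-module $\mathcal N$.
It contains $\cO_\Delta(C')+\varpi^c\cO_A^\circ(C')$.

Let $k=1$.
Evaluation of $zf$ at $x_0$ identifies $z^{-1}\cO_\Delta/\cO_\Delta$ with the affine line over the untilt of $C$.
On this line $\cL_\psi$ is attached to the $F$-torsor $H^0(\cO(x_0))$.
The torsor is a perfectoid open disc \cite[Proposition II.2.2]{FS}, and in particular it is connected.
So $\cL_\psi$ is non-trivial on the closed disc of some radius $R_0$, and it remains so over every $C'$.

We may assume that $f=[a]/z$ with $a\in C'$.
The map $\tau\mapsto(\tau a)^\sharp$ exhibits $\mathbb B$ as a limit of finite covers of the disc of radius $|a^\sharp|$, each totally ramified at $0$.
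A non-trivial local system with finite monodromy stays non-trivial on such covers.
Thus $f\in\mathcal N$ forces $|a^\sharp|<R_0$, which bounds $\norm{[a]}$ independently of $C'$.

Let $k>1$ and $f\in\mathcal N\cap z^{-k}\cO_\Delta(C')$.
By induction $zf=f_1+f_2$ with $f_1\in\cO_\Delta(C')$ and $f_2\in\varpi^{-c_{k-1}}\cO_A^\circ(C')$.
Since $\abs z=1$ on $A$, we have $\varpi^{c_{k-1}+c}f_2/z\in\mathcal N$, and hence $\varpi^{c_{k-1}+c}f_1/z\in\mathcal N$.
By the case $k=1$ we may take $c_k=c_{k-1}+c+c_1$.
\end{proof}

\end{document}
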